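\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{cor}[defin]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmaone}{Theorem A1}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\title{Special Lagrangian spheres and variation of the K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study how the special Lagrangians in a fixed homology class of a compact Calabi--Yau threefold depend on the K\"ahler class. We construct a simply connected threefold with a primitive homology class that contains immersed special Lagrangian spheres, and an embedded special Lagrangian, for one open set of K\"ahler classes. For another open set it contains no special Lagrangian cycle at all, smooth or singular. The complex structure is the same in both cases and the metrics are Ricci-flat. This disproves Joyce's conjecture that the weighted count of special Lagrangian homology spheres is independent of the K\"ahler class.
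\end{abstract}
\maketitle

\section{Introduction}
Special Lagrangian submanifolds of a Calabi--Yau manifold were introduced by Harvey and Lawson \cite{HL}. They are the submanifolds on which the K\"ahler form $\omega$ vanishes and the holomorphic volume form $\Omega$ has constant phase. Mirror symmetry relates them to holomorphic objects on another Calabi--Yau manifold, and so one would like to count them, as one counts curves or sheaves. Many are now known from gluing, and in good cases the gluing parametrises an open subset of the moduli space, as Talbot showed for asymptotically cylindrical gluing \cite{Tal}. A count needs more than this: it needs all the special Lagrangians in a homology class.

By McLean \cite{McL}, special Lagrangian rational homology spheres are rigid. In 1999, Joyce \cite{Jcount} proposed to count those in a class $\gamma\in H_3(X;\Z)$ of a threefold $X$ by
\begin{equation}\label{eq:count}
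I(\gamma)=\sum_{[L]=\gamma}|H_1(L;\Z)|,
\end{equation}
for a generic K\"ahler form and with possible corrections from multiple covers. He conjectured that $I(\gamma)$ is independent of the K\"ahler class, and changes by explicit rules as $[\Omega]$ crosses certain real hypersurfaces. Immersed spheres have to be included in the sum. If two spheres meet at several points, their connected sum at one of the points is only immersed, and it is these connected sums that produce the intersection number in Joyce's rules.

We shall show that the conjecture is false. By a \emph{special Lagrangian cycle} we mean a closed integral current whose tangent planes are special Lagrangian with a single phase, so that singularities, multiplicities and several components are all allowed. We prove

\begin{thma}[Theorem \ref{main}]
Let $n\geq1$. There exist a simply connected projective Calabi--Yau threefold $X$, a primitive class $\gamma\in H_3(X;\Z)$, and non-empty open subsets $U_+$ and $U_-$ of the K\"ahler cone of $X$, with the following properties.
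\begin{enumerate}[i)]
\item For the Ricci-flat metric in any class of $U_+$, $\gamma$ contains at least $2n$ distinct immersed special Lagrangian $3$-spheres. It also contains an embedded special Lagrangian diffeomorphic to the connected sum of $4n-1$ copies of $S^1\times S^2$.
\item For the Ricci-flat metric in any class of $U_-$, $\gamma$ contains no special Lagrangian cycle.
\end{enumerate}
Both conclusions persist under small deformations of the complex structure and of the K\"ahler form, whether or not the deformed metric is Ricci-flat.
\end{thma}

Since $\gamma$ is primitive, multiple covers play no part. Since the complex structure is fixed, none of Joyce's hypersurfaces is crossed. Hence we have

\begin{thmaone}
The count \eqref{eq:count} depends on the K\"ahler class. This is so both for Ricci-flat metrics and for generic K\"ahler metrics, and it remains so if $|H_1(L;\Z)|$ is replaced by any other positive weight.
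\end{thmaone}

The spheres in Theorem A have double points, and we make no claim about a count of embedded spheres only. Joyce has since proposed a programme \cite{Jconj} that retains only special Lagrangians whose Floer cohomology is unobstructed, in the sense of Akaho--Joyce \cite{AJ}. Theorem A does not contradict that programme. We expect our spheres to be obstructed, though we do not prove it. What the theorem shows is that a restriction of this kind cannot be avoided.

There is a substantial literature on existence. Connected sums at transverse intersections were constructed by Butscher \cite{But}, Y.-I.~Lee \cite{YLee}, D.~Lee \cite{DLee} and Joyce \cite{JV}, and we use Joyce's version. Lu \cite{Lu} found special Lagrangian tori in resolutions of flat orbifolds, away from the exceptional set. Hein--Sun \cite{HS} and Chiu--Lin \cite{CL} found spheres near nodal and adiabatic limits respectively. In the other direction, Li \cite{Li} studies calibrated cycles in adiabatic limits. None of these results compares two K\"ahler classes on one threefold.

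Our threefolds are Schoen's fibre products of rational elliptic surfaces \cite{Sch}, close to a flat orbifold limit. We first construct two special Lagrangian spheres $S$ and $S'$ whose intersection number is zero but which meet transversely at $4n$ points. Their connected sums give (i), with $\gamma=[S]+[S']$. To prove (ii), we use that a general such threefold has a second Ricci-flat metric close to the same orbifold, with a different identification of homology. This is an instance of the reflections of K\"ahler cones found by Wilson \cite{Wil}. For the second metric, a calibration argument confines any special Lagrangian cycle to a neighbourhood of finitely many level sets of a flat coordinate, while intersection numbers force a cycle in $\gamma$ to reach two different levels. The cycle must then fall into two pieces, and for a generic complex structure these cannot have the same phase.

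The paper is organised as follows. In section \ref{sec:sl} we collect the general results on special Lagrangians that we need. In section \ref{sec:ambient} we describe the threefolds, their Ricci-flat metrics, and the reflection. In section \ref{sec:resolve} we construct $S$ and $S'$ by gluing, with enough precision to locate their intersections, which we do in section \ref{sec:intersect}. In section \ref{sec:split} we prove the splitting result. Finally, we prove Theorem A in section \ref{sec:proof}.

\section{Special Lagrangians}\label{sec:sl}
In this section, we recall three standard results and note a consequence of the local Torelli theorem.

By a \emph{structure} on a compact $6$-manifold $X$ we mean a complex structure with a holomorphic volume form $\Omega$ and a K\"ahler form $\omega$, not necessarily Ricci-flat. We give structures the $C^\infty$ topology. A special Lagrangian cycle of phase $\vartheta$ is calibrated by $\Re(e^{-i\vartheta}\Omega)$ for a metric conformal to the K\"ahler metric \cite[section 2]{JV}. Its phase and mass are therefore determined by its homology class. The compactness theorem for integral currents \cite{Fed} and the monotonicity formula give

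\begin{prop}\label{compact}
Suppose that a sequence of structures converges, and that $\T_k$ is a special Lagrangian cycle for the $k$th structure, in a fixed homology class. Then a subsequence converges to a special Lagrangian cycle in that class for the limiting structure, and the supports converge in the Hausdorff sense. In particular, containing no special Lagrangian cycle in a given class is an open condition on structures.
\end{prop}

\begin{prop}[{\cite{McL}, \cite[section 2]{JV}}]\label{persist}
Let $L$ be a compact connected immersed special Lagrangian such that $H^2(X;\R)\to H^2(L;\R)$ is zero. Then for every sufficiently close structure there is a special Lagrangian close to $L$, with slightly different phase.
\end{prop}

The next result is the case we need of Joyce's connected sum theorems. In dimension three, the ``type'' of a transverse intersection in \cite{JV} is determined by its sign.

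\begin{thm}[{\cite[Theorems 9.7, 9.8 and 9.10]{JV}}]\label{joyce}
Let $L_1$ and $L_2$ be embedded special Lagrangian $3$-spheres with the same phase in a compact Calabi--Yau threefold, meeting transversely.
\begin{enumerate}[i)]
\item If there are intersection points of both signs, then $[L_1]+[L_2]$ contains an embedded special Lagrangian obtained by inserting a small Lawlor neck at every point of $L_1\cap L_2$ and perturbing.
\item Let $(\Omega_\eta,\omega_\eta)$ be a smooth family of structures through the given one, such that $\arg(\int_{L_1}\Omega_\eta/\int_{L_2}\Omega_\eta)$ has nonzero derivative at $\eta=0$. Then for all small $\eta$ of one sign, and for each positive intersection point $x$, there is an immersed special Lagrangian for $(\Omega_\eta,\omega_\eta)$, diffeomorphic to $L_1\#L_2$. It is obtained by inserting a small Lawlor neck at $x$ alone and perturbing, so that the other intersections remain as double points.
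\end{enumerate}
\end{thm}

\begin{defin}
A complex structure on $X$ is \emph{generic} if $\int_{\gamma_1}\Omega$ and $\int_{\gamma_2}\Omega$ are linearly independent over $\R$ whenever $\gamma_1,\gamma_2\in H_3(X;\Z)$ are linearly independent.
\end{defin}

\begin{lem}\label{generic}
Generic complex structures are dense in the local moduli space of a simply connected Calabi--Yau threefold.
\end{lem}
\begin{proof}
The local moduli space is smooth. By Baire's theorem, it suffices to show that the periods of a given pair cannot be dependent on an open set. If they were, one would vanish identically there, or their ratio would be a real holomorphic function and so locally constant. In either case a nonzero real class would pair to zero with $\Omega$ and its first derivatives. These span $H^{3,0}\oplus H^{2,1}$, and so the class would pair to zero with all of $H^3$, which is a contradiction.
\end{proof}

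\section{The ambient threefolds}\label{sec:ambient}
In this section, we define a flat orbifold $Y$ and its resolution $X_0$, and estimate the Ricci-flat metrics on $X_0$ that are close to $Y$. We then construct the reflection.

\subsection{The orbifold}
Fix $n\geq1$ and write $z_j=x_j+iy_j$. Let
\[
\Lambda_1=\Z+\Z i,\qquad \Lambda_2=\Z+\Z\tfrac{2-2i}{n},\qquad E_j=\C/\Lambda_j .
\]
The vectors $1$ and $1-2i$ are primitive in $\Lambda_2$ and span a sublattice of index $n$. Let $\Gamma$ be the group of maps
\[
(z_1,z_2,z_3)\mapsto\bigl(\pm(-1)^pz_1+\lambda_1,\ (-1)^pz_2+\lambda_2,\ \pm z_3+p+qi\bigr),
\]
where $\lambda_j\in\Lambda_j$, $p,q\in\Z$, and the two signs agree. It preserves the standard forms $\omega_0$ and $\Omega_0=dz_1\wedge dz_2\wedge dz_3$. Put $Y=\C^3/\Gamma$.

The coordinate $z_3$ gives a map from $Y$ to $\PP^1=(\C/\Z[i])/\pm1$ with general fibre $E_1\times E_2$. The singular set of $Y$ consists of sixteen disjoint elliptic curves. Over each of $0$ and $i/2$ they are the curves $\{a\}\times E_2$, and over each of $1/2$ and $(1+i)/2$ they are the curves $E_1\times\{a\}$, where $a$ runs through the $2$-torsion points. Near each curve, $Y$ is the product of the curve with a ball in $\C^2/\pm1$.

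Let $X_0$ be the blow-up of $Y$ along these curves, and let $\Omega$ be the pullback of $\Omega_0$. Forgetting $z_2$, or $z_1$, and resolving gives rational elliptic surfaces $R_1$ and $R_2$ with sections, and $X_0=R_1\times_{\PP^1}R_2$. Each $R_j$ has two singular fibres, of type $I_0^*$, and no point of $\PP^1$ has singular fibre in both. Such fibre products are simply connected Calabi--Yau threefolds \cite{Sch}. In particular they have holonomy $SU(3)$ and $h^{2,0}=0$.

We write the fibres of $R_1$ over $0$ and $i/2$ as
\begin{equation}\label{eq:fibre}
2\Theta+\sum_ae_a\qquad\text{and}\qquad 2\Theta'+\sum_ae'_a,
\end{equation}
where $e_a$ and $e'_a$ are the exceptional curves over $z_1=a$. Over a small disc about either point, $X_0$ is the product of $R_1$ with $E_2$. Thus for each $c\in H_1(E_2;\Z)$ we have classes $e_a\times c$, $e'_a\times c$ and $\Theta\times c$ in $H_3(X_0;\Z)$.

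Replacing the holomorphic coordinate $z_2$ by $z_2+\eta y_2$, for small real $\eta$, changes the modulus of $E_2$. It gives a smooth family $X_\eta=R_1\times_{\PP^1}R_2^\eta$ through $X_0$.

\subsection{The Ricci-flat metrics}
Near each singular curve choose flat unitary coordinates $\zeta$ along it and $(u,v)$ normal to it, and put $r^2=|u|^2+|v|^2$. Fix a small $r_0>0$, and for $0<\eps\ll r_0$ define on $X_0$ the weight
\[
\rho=\min\{\max\{r,\eps\},r_0\}.
\]
Constants will be independent of $\eps$. When we say that a tensor is $O(h)$, we mean that its $k$th derivative is bounded by $C_kh\rho^{-k}$ for every $k$. H\"older norms will be taken on balls of radius $\delta\rho$, for a small fixed $\delta$, after rescaling to unit size.

The Eguchi--Hanson metric has potential $K(r^2)$, where
\[
K'(r^2)=\sqrt{1+\eps^4/r^4},\qquad K(r^2)=r^2+O(\eps^4/r^2)\ \text{ for }r\geq\eps .
\]
Cut off $K-r^2$ on $r_0\leq r\leq2r_0$ to obtain $\tilde K$. This gives a K\"ahler form $\tilde\omega$ on $X_0$, equal to $\frac i2\partial\bar\partial(|\zeta|^2+\tilde K)$ near the singular curves and to $\omega_0$ elsewhere. Its metric has uniformly bounded geometry on the rescaled balls. The following is the usual Kummer construction; compare \cite{BM,Don}.

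\begin{prop}\label{ambient}
The Ricci-flat K\"ahler form in the class $[\tilde\omega]$ is $\omega_\eps=\tilde\omega+i\partial\bar\partial\varphi$ with $\varphi=O(\eps^4)$.
\end{prop}
\begin{proof}
The Monge--Amp\`ere equation has the form $\Delta\varphi=f+Q(\varphi)$, where $f=O(\eps^4)$, $Q$ is quadratic and cubic in $\partial\bar\partial\varphi$, and both have mean zero. The Ricci curvature and diameter of $\tilde\omega$ are bounded and its volume is bounded below, so its Sobolev and Poincar\'e constants are uniform. Moser iteration and the Schauder estimate therefore give, for $\varphi$ of mean zero,
\[
\|\varphi\|_{C^{2,\alpha}}\leq C\bigl(\|\Delta\varphi\|_{L^4}+\|\rho^2\Delta\varphi\|_{C^{0,\alpha}}\bigr).
\]
Now $\|\rho^{-4}\|_{L^4}\leq C\eps^{-3}$ and $\rho^{-2}\leq\eps^{-2}$. Hence $\Delta^{-1}Q$ has Lipschitz constant at most $C\eps^{-3}\eps^4$ on a ball of radius $C\eps^4$ in $C^{2,\alpha}$, and the contraction mapping theorem applies. The higher derivatives are estimated by elliptic regularity on the rescaled balls.
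\end{proof}

Moser's argument for the path $\tilde\omega+ti\partial\bar\partial\varphi$ gives a diffeomorphism $\Phi$, moving points by $O(\eps^4/\rho)$, with
\begin{equation}\label{eq:moser}
\Phi^*\omega_\eps=\tilde\omega,\qquad \hat\Omega:=\Phi^*\Omega=\Omega+O(\eps^4/\rho^2).
\end{equation}
To find special Lagrangians for $(\Omega,\omega_\eps)$, it thus suffices to find submanifolds on which $\tilde\omega$ and $\Im\hat\Omega$ vanish.

We shall also use the map $(u,v)\mapsto\tilde K'(r^2)^{1/2}(u,v)$, extended by the identity. It is a symplectomorphism from the complement of the exceptional divisors in $(X_0,\tilde\omega)$ to the region $\{r>\eps\}$ of $(Y,\omega_0)$. We refer to it as the \emph{Darboux coordinates}. In these coordinates, for $r\geq2\eps$, the metric and $\Omega$ differ from the flat ones by $O(\eps^4/r^4)$.

\subsection{The reflection}
\begin{prop}\label{flop}
For each small $\eta$ there are two smooth families $\mathcal X$ and $\mathcal X^+$ over a disc, both with central fibre $X_\eta$, which are isomorphic over the punctured disc. Comparing the two resulting identifications of a nearby fibre with the central fibre gives an automorphism $w$ of $H_3(X_0;\Z)$, independent of $\eta$. For all $\gamma\in H_3(X_0;\Z)$,
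\begin{enumerate}[i)]
\item $w\gamma\cdot(e_a\times c)=\gamma\cdot((e_a+\Theta)\times c)$ and $w\gamma\cdot(e'_a\times c)=\gamma\cdot(e'_a\times c)$;
\item $w\gamma$ and $\gamma$ have the same image in $H_3(Y;\R)$.
\end{enumerate}
\end{prop}
\begin{proof}
Deform the Weierstrass model of $R_1$ over a disc so that the other members are smooth. After a base change, this family has a simultaneous resolution $\mathcal R$ with central fibre $R_1$, by Brieskorn \cite{Bri}. The $(-2)$-curve $\Theta$ does not extend to the nearby surfaces, since their elliptic fibres are irreducible. We may therefore perform the elementary modification of Burns--Rapoport \cite{BR} along $\Theta$. This gives a second smooth family $\mathcal R^+$ with central fibre $R_1$, isomorphic to $\mathcal R$ away from $\Theta$. The two identifications of a nearby fibre with $R_1$ differ by a diffeomorphism supported near $\Theta$, which acts on $H_2$ as the reflection in $\Theta$.

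As $\Theta$ lies in an elliptic fibre, $\mathcal R^+$ still maps to $\PP^1$. Let $\mathcal X$ and $\mathcal X^+$ be the fibre products of $\mathcal R$ and $\mathcal R^+$ with $R_2^\eta$. They are smooth after shrinking the disc. Then $w$ is induced by the product of the above diffeomorphism with the identity of $E_2$, and is supported in the part $\mathcal N$ of $X_0$ over a small disc about $0\in\PP^1$. The reflection exchanges $e_a$ and $e_a+\Theta$, which proves (i).

The class $w\gamma-\gamma$ comes from $H_3(\mathcal N)$, which is spanned by the classes $e_a\times c$ and $\Theta\times c$. On the other hand, $H^3(Y;\R)$ consists of the $\Gamma$-invariant constant forms, and each of these has exactly one differential from each of the three factors of $\C^3$. They therefore vanish on the fibres of $Y\to\PP^1$, which proves (ii).
\end{proof}

\section{Resolving flat special Lagrangian spheres}\label{sec:resolve}
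In this section, we define two flat special Lagrangians $Z$ and $Z'$ in $Y$, and show in Theorem \ref{resolve} that they deform to smooth special Lagrangian spheres in $X_0$. We also find the deformation to leading order, which is $\eps^2$.

\subsection{The flat spheres}
Consider the two planes in $\C^3$ with orthonormal coordinates $(x,s,t)$ given by
\[
(x,\ s,\ t)\qquad\text{and}\qquad\Bigl(x,\ \tfrac{1-2i}{\sqrt5}\,s,\ \tfrac i2+\tfrac{1+2i}{\sqrt5}\,t\Bigr).
\]
Both are special Lagrangian of phase $0$. Put $\ell=1/2$ for the first and $\ell=\sqrt5/2$ for the second. The stabiliser of each in $\Gamma$ is generated by translations in $x$ and $s$, the former of period $1$, and the involutions
\[
(x,s,t)\mapsto(-x,s,-t),\qquad (x,s,t)\mapsto(x,-s,2\ell-t).
\]
Let $Z$ and $Z'$ be the images of the planes in $Y$. Each is $T^2\times[0,\ell]$ with the $x$-circle folded at one end and the $s$-circle folded at the other, and so is an embedded $3$-sphere. Each meets the singular set of $Y$ in four \emph{singular circles}: two in the $s$-direction at $t=0$ and $x\in\{0,\frac12\}$, and two in the $x$-direction at $t=\ell$.

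$Z$ lies over an arc from $0$ to $1/2$ in $\PP^1$, and $Z'$ over an arc from $i/2$ to $(1+i)/2$. These arcs cross exactly once, at their midpoints $z_3=1/4$ and $z_3=1/4+i$. In the fibre there, the two $s$-circles meet at $n$ points of $E_2$. Hence $Z\cap Z'$ consists of $n$ circles in the $x$-direction, at $t=\ell/2$ in both spheres, and the intersection is clean.

Let $P$ be either $Z$ or $Z'$. We define a closed and coclosed $1$-form $\beta_P$ on the complement of its singular circles. For $x_0\in\{0,\frac12\}$, let $\theta_{x_0}(x,t)$ be the multivalued harmonic function on $0<t<2\ell$ with $\partial_t\theta_{x_0}=0$ at $t=\ell$ and
\[
\partial_x\theta_{x_0}=\pi\Bigl(1+2\sum_{k\geq1}\frac{\cosh2\pi k(\ell-t)}{\cosh2\pi k\ell}\cos2\pi k(x-x_0)\Bigr).
\]
As $t\to0$, the right hand side tends to $\pi$ times the delta function at $x_0$. By Schwarz reflection, $d\theta_{x_0}$ extends to a form that is invariant under both involutions. It is smooth except along the singular circle at $x_0$, where it is minus the angular form plus a smooth form. Exchanging the roles of $x$ and $s$ gives similar forms for the two circles at $t=\ell$, and these have no $dx$ component.

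Let $\beta_P$ be half the sum of the four forms. At $t=\ell/2$ we have
\begin{equation}\label{eq:beta}
\beta_P(\partial_x)=\pi\Bigl(1+2\sum_{j\geq1}\frac{\cosh2\pi j\ell}{\cosh4\pi j\ell}\cos4\pi jx\Bigr).
\end{equation}
Near a singular circle, let $\xi$ be the coordinate along it and $(r,\theta)$ polar coordinates on the normal plane in $P$. Then
\begin{equation}\label{eq:betalocal}
\beta_P=\pm\tfrac12d\theta+b\,d\xi+dh,
\end{equation}
where $b$ is a constant and $h$ is a smooth harmonic function, invariant under $\theta\mapsto\theta+\pi$.

We identify a $1$-form $\alpha$ on $P$ with its graph $\{p+J\alpha_p^\sharp\}$ in $Y$. If $\alpha$ is closed, its graph is Lagrangian, and $\Im\Omega_0$ pulls back to $\dv\alpha-\det\nabla\alpha$ times the flat volume form.

\subsection{The local model}
Near a singular circle, $P$ is the product of the circle with $\Pi/\pm1$ for a Lagrangian plane $\Pi\subset\C^2$. Choose the unitary coordinates so that $\Pi=\{v=\bar u\}$. The action $(u,v)\mapsto(e^{i\psi}u,e^{-i\psi}v)$ on the Eguchi--Hanson space has moment map proportional to $\mu=K'(r^2)(|u|^2-|v|^2)$. Let $D_\pm$ be the closure of
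\[
\{\mu=\pm\eps^2,\ uv\in\R_{>0}\}.
\]

\begin{lem}\label{disc}
$D_\pm$ is a smooth embedded disc, special Lagrangian with the same phase as $\Pi$, which meets the exceptional curve transversely at one point. In the Darboux coordinates, $D_+$ and $D_-$ are, away from that point, the graphs over $\Pi$ of the two forms $\pm\frac12\eps^2d\theta$, in some order.
\end{lem}
\begin{proof}
Exchanging $u$ and $v$ exchanges $D_+$ and $D_-$. In the coordinates $A=u^2$, $B=v/u$ on the resolution we have $uv=AB$, and solving $\mu=\eps^2$ gives
\[
D_+=\{A=2\eps^2\bar B/(1-|B|^4):|B|<1\}.
\]
This is a smooth disc, meeting $\{A=0\}$ transversely at $B=0$. It is invariant under the action and lies in a level set of $\mu$, so it is Lagrangian. The contraction of $du\wedge dv$ with the generator of the action is $i\,d(uv)$. Hence $du\wedge dv$ is imaginary on $D_+$, as it is on $\Pi$.

In the Darboux coordinates, $D_\pm$ is given by $|u|^2-|v|^2=\pm\eps^2$ and $uv>0$. Put $U=(u+\bar v)/\sqrt2$ and $V=(u-\bar v)/\sqrt2$, so that $\Pi=\{V=0\}$. The conditions become $V\bar U=\pm\eps^2/2$ and $|U|>\eps/\sqrt2$. As $J$ takes a displacement $\delta U$ to the displacement $\delta V=i\,\delta U$, this is the stated graph.
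\end{proof}

\subsection{The approximate special Lagrangian}
Put $\lambda=|\log\eps|$. Let $\chi$ be a fixed smooth function of $\log r/\log\eps$, equal to $0$ for $r\leq\eps^{2/3}$ and to $1$ for $r\geq\eps^{1/3}$. (A logarithmic cutoff around a circle was also used by Salur \cite{Sal}.) Since $\log r$ is harmonic,
\begin{equation}\label{eq:chi}
d\chi=O(\lambda^{-1}r^{-1}),\qquad\Delta\chi=O(\lambda^{-2}r^{-2}).
\end{equation}
In the Darboux coordinates, take the graph over $P$ of $\eps^2\beta_P$, modified near each singular circle to
\[
\eps^2\bigl(\pm\tfrac12d\theta+b\,d\xi+d(\chi h)\bigr).
\]
For $r\leq\eps^{2/3}$, this is part of the product of $D_+$ or $D_-$ with a translate of the circle, by Lemma \ref{disc}. Filling in the rest of these products gives an embedded Lagrangian sphere $L$ in $(X_0,\tilde\omega)$.

Give $L$ the induced metric, with Laplacian $\Delta=\dv\nabla$. For $r\geq2\eps$ this metric differs from the flat metric of $P$ by $O(\eps^2/r^2)$. Rescaled by $\eps^{-1}$ about a point with $\rho\leq R\eps$, it converges as $\eps\to0$ to $D\times\R$, where $D$ is the disc of Lemma \ref{disc} for $\eps=1$.

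On the rescaled balls, $L$ has uniformly bounded geometry in $X_0$. The normal exponential map and Moser's argument along its fibres therefore give a Lagrangian neighbourhood of $L$ of radius $\delta\rho$, with uniform bounds on these balls. For a function $f$ on $L$, let $F(f)$ be the pullback of $\Im\hat\Omega$ to the graph of $df$, divided by the volume form of $L$. As $L$ projects to a cycle homologous to $P$, we have $\int_LF(f)=0$ for all $f$.

We shall solve $F(f)=0$ using the norms
\[
\|f\|=\|\rho\,df\|_{C^{1,\alpha}},\qquad \|e\|'=\|W^{-1}\rho^2e\|_{C^{0,\alpha}},\qquad\text{where}\quad W=\rho+\frac\eps\rho+\frac1\lambda .
\]
The weight is chosen so that the sum of $W$ over the dyadic values of $\rho$ in $[\eps,r_0]$ is bounded.

\begin{lem}\label{errors}
We have $\|F(0)\|'\leq C\eps^2/\lambda$. Write $F(f)=F(0)+\Delta f+E(f)$. If $\|f_1\|$ and $\|f_2\|$ are at most a small multiple of $\eps^2$, then
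\[
\|E(f_1)-E(f_2)\|'\leq C\bigl(\lambda^{-1}+\eps^{-2}(\|f_1\|+\|f_2\|)\bigr)\|f_1-f_2\|.
\]
\end{lem}
\begin{proof}
For $r\leq\eps^{2/3}$, $L$ is special Lagrangian for $\Omega$, so $F(0)=O(\eps^4/\rho^2)$ by \eqref{eq:moser}. For $r\geq\eps^{2/3}$, since $\beta_P$ and $dh$ are coclosed,
\[
F(0)=\eps^2\bigl(2\,d\chi\cdot dh+h\,\Delta\chi\bigr)+O(\eps^4/\rho^4),
\]
where the first term is computed in the flat metric. By \eqref{eq:chi}, $\rho^2$ times the first term is $O(\eps^2\lambda^{-1}(\rho+\lambda^{-1}))$. Also $\rho^2$ times the second is $O(\eps^{7/3}\cdot\eps/\rho)$ in this region. Hence $F(0)=O(\eps^2W\lambda^{-1}\rho^{-2})$ everywhere, which gives the first estimate.

In particular, the phase of $L$ is $O(W/\lambda)$. By Cartan's formula the derivative of $F$ at zero is $f\mapsto\dv(\mathsf A\nabla f)$, where $\mathsf A$ differs from the identity by the cosine of the phase minus one, and by terms $O(\eps^2)$ coming from $\hat\Omega$. Thus $\mathsf A=1+O(W/\lambda)$, which accounts for the term $\lambda^{-1}$.

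Finally, on each rescaled ball $F(f)$ is a uniformly smooth function of $\rho^{-1}df$ and $\nabla df$. So the remaining part of $E(f_1)-E(f_2)$ is bounded there by $C\rho^{-4}(\|f_1\|+\|f_2\|)\|f_1-f_2\|$, and $W^{-1}\rho^{-2}\leq\eps^{-2}$.
\end{proof}

\subsection{The gluing theorem}
\begin{prop}\label{linear}
For small $\eps$ and all $f\in C^{2,\alpha}(L)$, we have $\|f\|\leq C\|\Delta f\|'$.
\end{prop}
\begin{proof}
Suppose not. Then along some sequence $\eps\to0$ there are functions with $\|f\|=1$ and $\|\Delta f\|'\to0$. By the Schauder estimate, $\sup\rho|df|$ is bounded below. We shall show that it tends to zero.

First fix $R$ and consider the region $\rho\leq3R\eps$. After rescaling about points of this region and subtracting constants, a subsequence of the $f$ converges in $C^2_{\mathrm{loc}}$ to a harmonic function $f_\infty$ on $D\times\R$ with $|df_\infty|\leq C/\rho$. The derivative of $f_\infty$ along $\R$ is harmonic, and tends to zero at the end of $D$ uniformly along $\R$. By the maximum principle, applied to a limit of translates, it vanishes. Thus $f_\infty$ is a harmonic function on $D$ of at most logarithmic growth. As $D$ is rotationally symmetric with one conical end, it is conformally $\C$, and $f_\infty$ is constant. Hence
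\begin{equation}\label{eq:neck}
\rho|df|+\rho^2|\nabla df|\to0\quad\text{uniformly on }\rho\leq3R\eps .
\end{equation}

On the rest of $L$, regard $f$ as a function on a flat $3$-torus covering $P$, with tubes about the singular circles removed. In each tube let $\bar f(\xi)$ be the mean of $f$ over the circle $r=R\eps$. Let $\tilde f$ equal $\bar f$ for $r\leq R\eps$ and $f$ for $r\geq2R\eps$, interpolating by a cutoff function. With $\Delta_0$ the flat Laplacian, \eqref{eq:neck} and the comparison of metrics give
\[
|\Delta_0\tilde f|\leq o(1)(R\eps)^{-2}\ \text{ on }r\leq2R\eps,\qquad
|\Delta_0\tilde f|\leq C\Bigl(o(1)W+\frac{\eps^2}{\rho^2}\Bigr)\rho^{-2}\ \text{ elsewhere}.
\]
The gradient of the Green's function of the torus is bounded by $C|p-p'|^{-2}$. Moreover, for any $a>0$, integrating over a tube of radius $a$ gives
\[
\int_{r(p')\leq a}a^{-2}|p-p'|^{-2}\,dp'\leq\frac C{\max\{a,\rho(p)\}} .
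\]
Summing over dyadic values of $a\geq R\eps$, we obtain $\rho|df|\leq o(1)+CR^{-2}$ on $r\geq2R\eps$, with $C$ independent of $R$. Since $R$ is arbitrary, this and \eqref{eq:neck} give the contradiction.
\end{proof}

\begin{thm}\label{resolve}
For small $\eps$ there are embedded special Lagrangian spheres $S$ and $S'$ of phase $0$ in $(X_0,\omega_\eps)$, isotopic to the Lagrangians $L$ constructed from $P=Z$ and $P=Z'$ respectively. Each lies within $C\eps$ of the corresponding $P$. Over a compact subset of the smooth part of $P$, it is the graph of $\eps^2\beta_P+o(\eps^2)$, with the error measured in $C^1$.
\end{thm}
\begin{proof}
The function $F(0)+E(f)=F(f)-\Delta f$ has integral zero. We may therefore consider the map $f\mapsto-\Delta^{-1}(F(0)+E(f))$ on functions of mean zero. By Lemma \ref{errors} and Proposition \ref{linear}, it is a contraction of the ball of radius $C'\eps^2/\lambda$, for a suitable $C'$ and small $\eps$. Its fixed point solves $F(f)=0$, and is smooth by elliptic regularity. The image under $\Phi$ of the graph of $df$ is the required special Lagrangian. The last two statements follow from $\|f\|\leq C'\eps^2/\lambda$ and the estimate for $\Phi$.
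\end{proof}

\section{The intersection of the spheres}\label{sec:intersect}
In this section, we find $S\cap S'$, and compute some intersection numbers of the class
\[
\gamma=[S]+[S']\in H_3(X_0;\Z),
\]
which is independent of $\eps$.

\begin{prop}\label{intersect}
For small $\eps$, $S$ and $S'$ meet in exactly $4n$ points. The intersections are transverse, and $2n$ of them have each sign.
\end{prop}
\begin{proof}
All the intersections lie near the $n$ circles of $Z\cap Z'$. Near one of these, $Z$ and $Z'$ are the products of the circle $\{y_1=0\}\subset E_1$ with two transverse planes in $\C^2$. By Theorem \ref{resolve} and the implicit function theorem, for each $x$ the slices $x_1=x$ of $S$ and $S'$ have projections to $\C^2$ that meet transversely at a single point, at distance $O(\eps^2)$ from the origin. At that point the $y_1$ coordinates of $S$ and $S'$ differ by $\eps^2G(x)+o(\eps^2)$, in $C^1$, where $G$ is the restriction of $\beta_Z(\partial_x)-\beta_{Z'}(\partial_x)$ to the circle. So it suffices to show that $G$ has exactly four zeros, all simple. They then give transverse intersections, whose signs alternate with the sign of $G'$.

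The constant terms in \eqref{eq:beta} cancel, leaving
\[
G(x)=2\pi\sum_{j\geq1}c_j\cos4\pi jx,\qquad c_j=\frac{\cosh\pi j}{\cosh2\pi j}-\frac{\cosh\sqrt5\pi j}{\cosh2\sqrt5\pi j}.
\]
We have $|c_j|\leq2e^{-\pi j}$, and hence $\sum_{j\geq2}j|c_j|<0.01$, whereas $c_1>0.04$. Thus $G/2\pi c_1$ differs from $\cos4\pi x$ by less than $1/4$, and its derivative differs from $-4\pi\sin4\pi x$ by less than $\pi$. It follows that $G$ has one simple zero in each of the four intervals where $|\cos4\pi x|\leq1/4$, and no others.
\end{proof}

\begin{lem}\label{numbers}
The class $\gamma$ is primitive. There are $c,c'\in H_1(E_2;\Z)$ such that
\[
w\gamma\cdot(e_{i/2}\times c)=\pm1,\qquad w\gamma\cdot(e'_0\times c')=\pm1 .
\]
\end{lem}
\begin{proof}
Choose $c$ and $c'$ to meet the $s$-circles of $Z$ and $Z'$, respectively, once. Only $S$ reaches the fibre over $0$, and only $S'$ reaches the fibre over $i/2$.

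By Lemma \ref{disc}, $\gamma\cdot(e_0\times c)=\sigma$ for some $\sigma=\pm1$, so $\gamma$ is primitive. The sign in \eqref{eq:betalocal} is the same at $x=0$ and $x=\frac12$. The two local models there are therefore translates of each other, and $\gamma\cdot(e_{1/2}\times c)=\sigma$ also. The intersection numbers for the other two values of $a$ vanish.

The class $(2\Theta+\sum e_a)\times c$ is represented in a general fibre of $X_0\to\PP^1$, by \eqref{eq:fibre}, and we may choose this fibre to miss $S$ and $S'$. Hence $\gamma\cdot(\Theta\times c)=-\sigma$, and Proposition \ref{flop}(i) gives $w\gamma\cdot(e_{i/2}\times c)=-\sigma$. It also gives $w\gamma\cdot(e'_0\times c')=[S']\cdot(e'_0\times c')=\pm1$.
\end{proof}

\section{Splitting of special Lagrangian cycles}\label{sec:split}
In this section, we show that every special Lagrangian cycle in the reflected class $w\gamma$ is disconnected. We first need a lower bound for mass that is uniform in $\eps$. Its purpose is to rule out thin tubes running along the exceptional divisors, which would be invisible in the limit $\eps\to0$.

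\begin{lem}\label{density}
There are $c_0,r_1>0$, independent of $\eps$, with the following property. If $\T$ is a special Lagrangian cycle in $(X_0,\omega_\eps)$ and $p$ is in its support, then $\T$ has mass at least $c_0R^3$ in the ball $B_R(p)$, for all $R\leq r_1$.
\end{lem}
\begin{proof}
Multiplying $\Omega$ by a unit constant, we may suppose that the phase is $0$. For $R\leq\delta\rho(p)$, the claim is the usual monotonicity formula. After decreasing $c_0$, it follows for $R\leq C_1\rho(p)$, for any fixed $C_1$. We may thus suppose that $\rho(p)$ is much smaller than $R$. Then $p$ is within $C\rho(p)$ of a point $p'$ of an exceptional divisor.

Let $d$ be the distance from $p'$ in the product of $\C$ with the Eguchi--Hanson metric, and let $m(t)$ be the mass of $\T$ in $\{d<t\}$. By Proposition \ref{ambient}, the Ricci-flat metric agrees with this product up to a factor $1+O(\eps^2)$. Centre $\zeta$ at $p'$. The Euler field $\mathsf E=\zeta\partial_\zeta+u\partial_u+v\partial_v$ lifts to a holomorphic vector field on the resolution, and $\Omega=\frac13d(\iota_{\mathsf E}\Omega)$. The corresponding real vector field has squared length
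\[
|\zeta|^2+\frac{r^4}{\sqrt{r^4+\eps^4}}\leq|\zeta|^2+r^2\leq(d+C\eps)^2
\]
in the product metric. Since $\T$ is closed and calibrated, Stokes' theorem and the slicing inequality give, for almost all $t$,
\[
m(t)\leq\tfrac13(1+C\eps^2)(t+C\eps)\,m'(t).
\]
So $m(t)/(t+C\eps)^{3-C'\eps^2}$ is non-decreasing. We know that $m(t)\geq ct^3$ when $t$ is a suitable fixed multiple of $\rho(p)\geq\eps$. As $\eps^{C'\eps^2}\to1$, it follows that $m(R/2)\geq cR^3$, with a smaller $c$.
\end{proof}

Let $y\colon Y\to[0,\frac12]$ be the distance from $y_1$ to $\Z$, and write $y$ also for its pullback to $X_0$.

\begin{prop}\label{levels}
For small $\eps$, the support of every special Lagrangian cycle in $(X_0,\omega_\eps)$ in the class $w\gamma$ misses some level set $\{y=y_0\}$ with $0<y_0<\frac12$.
\end{prop}
\begin{proof}
Suppose that $\T_k$ are counterexamples with $\eps_k\to0$. By Proposition \ref{flop}(ii), $w\gamma$ has the same image in $H_3(Y;\R)$ as $[Z]+[Z']$. So the $\T_k$ have phase $0$, and their masses tend to $\mathsf V=\operatorname{Vol}Z+\operatorname{Vol}Z'$.

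Choose a Lipschitz map from the Eguchi--Hanson space to $\C^2/\pm1$ that agrees with the blow-down outside a compact set. Rescaling it gives uniformly Lipschitz maps $(X_0,\omega_{\eps_k})\to Y$, homotopic to the blow-down and equal to it where $r\geq C\eps_k$. After passing to a subsequence, the images of the $\T_k$ converge to an integral cycle $\T$ in $Y$, homologous over $\R$ to $Z+Z'$.

Away from the singular set, the metrics converge smoothly, so $\T$ is calibrated by $\Re\Omega_0$ there and the mass measures converge. The singular set is two-dimensional, and so carries none of the mass of $\T$. Hence $\T$ has mass $\int_\T\Re\Omega_0=\mathsf V$. No mass has therefore been lost at the singular set, and the mass measures converge on all of $Y$. By Lemma \ref{density}, every limit of points in the supports of the $\T_k$ lies in the support of $\T$.

Now consider the $\Gamma$-invariant closed form
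\[
\psi=dx_1\wedge\Re(dz_2\wedge dz_3).
\]
It has comass one, and it calibrates both $Z$ and $Z'$. Thus $\int_\T\psi=\mathsf V$, and it calibrates $\T$ too. Every plane calibrated by $\psi$ contains $\partial/\partial x_1$. The tangent planes of $\T$ are also Lagrangian, so $dy_1$ vanishes on them.

It follows that almost every slice of $\T$ by $y$ is zero. Hence, for almost all $y'<y''$, the restrictions of $\T$ to $\{y<y'\}$, $\{y'<y<y''\}$ and $\{y>y''\}$ are calibrated integral cycles. Their masses are periods of $\Re\Omega_0$. These periods form a finitely generated subgroup of $\mathbb Q$, since all our lattices lie in $\mathbb Q(i)$, so the nonzero masses are bounded below. Therefore $\T$ is supported in finitely many level sets of $y$. Any other level set is missed by $\T_k$ for large $k$, which is a contradiction.
\end{proof}

\begin{cor}\label{split}
Fix a small $\eps$. There is a neighbourhood $\mathcal V$ of the structure $(X_0,\Omega,\omega_\eps)$ such that, for every structure in $\mathcal V$ whose complex structure is generic, the class $w\gamma$ contains no special Lagrangian cycle.
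\end{cor}
\begin{proof}
By Proposition \ref{compact}, the conclusion of Proposition \ref{levels} holds for all structures in some neighbourhood $\mathcal V$. For such a structure, a special Lagrangian cycle in $w\gamma$ is a sum $\T_1+\T_2$ of special Lagrangian cycles with the same phase, supported in $\{y<y_0\}$ and $\{y>y_0\}$ respectively.

The cycle $e'_0\times c'$ lies in $\{y=0\}$, and $e_{i/2}\times c$ lies in $\{y=\frac12\}$. By Lemma \ref{numbers}, the intersection numbers with these two cycles are $(\pm1,0)$ for $\T_1$ and $(0,\pm1)$ for $\T_2$. So $[\T_1]$ and $[\T_2]$ are linearly independent. Their periods have the same phase, and hence the complex structure is not generic.
\end{proof}

\section{Proof of Theorem A}\label{sec:proof}
We now combine the existence and non-existence results on a single complex manifold. Since $h^{2,0}=0$, a K\"ahler class on one of our threefolds remains K\"ahler on all sufficiently small deformations. The Ricci-flat metric depends smoothly on the complex structure and the class.

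\begin{thm}[Theorem A]\label{main}
There is a deformation $X$ of $X_0$, with non-empty open subsets $U_\pm$ of its K\"ahler cone, for which the primitive class $\gamma=[S]+[S']$ has the properties stated in Theorem A.
\end{thm}
\begin{proof}
Fix $\eps$ so small that Proposition \ref{intersect} and Corollary \ref{split} apply, and put $\kappa=[\omega_\eps]$. We shall make three successive small deformations of the complex structure.

By Proposition \ref{intersect} and Theorem \ref{joyce}(i), the class $\gamma$ in $(X_0,\omega_\eps)$ contains an embedded special Lagrangian $N$. It is obtained from two spheres by inserting $4n$ necks, and so is the connected sum of $4n-1$ copies of $S^1\times S^2$. Its second homology is generated by the $2$-spheres in the necks, which lie in small balls of $X_0$. By Proposition \ref{persist}, we may shrink $\mathcal V$ so that $N$ persists for all structures in $\mathcal V$.

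First we deform to $X_\eta$, with the Ricci-flat metric in the class $\kappa$. The holomorphic volume form is pulled back from $dz_1\wedge(dz_2+\eta\,dy_2)\wedge dz_3$. Its period on $S$ is constant, while its period on $S'$ is multiplied by $1-2\eta/(1-2i)$. The hypothesis of Theorem \ref{joyce}(ii) therefore holds. We may thus fix $\eta$ so that this structure lies in $\mathcal V$, and so that each of the $2n$ positive intersection points gives an immersed special Lagrangian sphere in $\gamma$. These spheres are distinct, as each has a double point near every point of $S\cap S'$ but its own. By Proposition \ref{persist}, there is an open neighbourhood $\mathcal V'\subset\mathcal V$ of this structure in which they all persist and remain distinct.

Secondly, let $X'$ be a common fibre of the families $\mathcal X$ and $\mathcal X^+$ of Proposition \ref{flop}, over a point close to the origin. The two families give two diffeomorphisms
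\[
\phi_+,\phi_-\colon X'\to X_0,\qquad\text{with}\quad(\phi_-)_*=w\circ(\phi_+)_*\ \text{ on }H_3 .
\]
Each carries the complex structure of $X'$ to one close to that of $X_\eta$. Hence $\kappa_\pm=\phi_\pm^*\kappa$ are both K\"ahler classes on $X'$, and $\phi_\pm$ carries the Ricci-flat structure in the class $\kappa_\pm$ into $\mathcal V'$.

Thirdly, by Lemma \ref{generic}, we may deform $X'$ slightly to a threefold $X$ with generic complex structure, for which the last sentence still holds. It is simply connected, and it is projective because $h^{2,0}=0$. Identify $H_3(X;\Z)$ with $H_3(X_0;\Z)$ by $\phi_+$.

For the Ricci-flat metric in $\kappa_+$, the class $\gamma$ contains the $2n$ spheres and $N$, by the definition of $\mathcal V'$. For the Ricci-flat metric in $\kappa_-$, a special Lagrangian cycle in $\gamma$ would be carried by $\phi_-$ to one in $w\gamma$, for a structure in $\mathcal V$ with generic complex structure. By Corollary \ref{split}, there is none.

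Finally, the first conclusion is an open condition on structures by Proposition \ref{persist}, and the second is open by Proposition \ref{compact}. This gives the neighbourhoods $U_\pm$ of $\kappa_\pm$, and the persistence statement.
\end{proof}

\begin{rmk}
For K\"ahler forms near the Ricci-flat ones, the sum \eqref{eq:count} is empty in $U_-$. In $U_+$ its terms are positive and at least $2n$ of them equal $1$. So Theorem A1 follows without a classification of the special Lagrangians in $U_+$, and whether or not the sum there is finite.
\end{rmk}

\end{document}
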